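\documentclass[12pt]{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{enumitem}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{question*}{Question}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{lemma*}{Lemma}
\newtheorem{thmintro}{Theorem}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\N}{{\mathbb{N}}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\PU}{\operatorname{PU}}

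\title{Convex Besse domains that are not ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every $n\geq 14$ the standard contact sphere $S^{2n-1}$ carries Besse contact forms that are not strictly contactomorphic to the boundary of any ellipsoid. The examples bound convex domains arbitrarily $C^\infty$-close to the ball, and their Reeb flows are smoothly conjugate to linear flows. They come from Hamiltonian circle actions on $\CP^{n-1}$, with the Fubini--Study form, that can be linearized smoothly but not symplectically.
\end{abstract}

\section{Introduction and results}

The boundary of a smooth compact star-shaped domain $W\subset\R^{2n}$ inherits a contact form from the radial Liouville form. We call $W$ \emph{Besse} when every Reeb orbit of this form is closed, and \emph{Zoll} when the Reeb flow is a free circle action. Rational ellipsoids are Besse, and the Zoll ones among them are the linear symplectic images of balls.

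For $n=2$ there is nothing else: a Besse form on $S^3$ is strictly contactomorphic to the boundary of an ellipsoid, see \cite{CGM} and \cite[Theorem 1.1]{MR}. In higher dimensions, Ustilovsky \cite{Ust} found Besse forms on spheres whose contact structures are not standard. For the standard structure, the known results point towards rigidity. Ginzburg, G\"urel and Mazzucchelli \cite{GGM} characterized convex Besse domains by their spectral invariants. Mazzucchelli and Radeschi \cite{MR} proved that the strata and the spectral invariants of a convex Besse domain behave like those of an ellipsoid, and observed that ellipsoids are the only known examples. Gutt, Ramos and Tanny then dispensed with convexity:

\begin{theorem*}[{\cite[Theorems 2 and 4]{GRT}}]
Let $W$ be a Besse star-shaped domain and, for a period $T$, let $Y_T$ be the fixed set of the time-$T$ Reeb flow. Then $Y_T$ is a mod $2$ homology sphere. The Ekeland--Hofer capacities of $W$ are the periods in increasing order, where $T$ is listed $\frac12(\dim Y_T+1)$ times.
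\end{theorem*}

Behind these results lies the classification problem, which is recorded as open in \cite{GRT}.

\begin{question*}[{\cite[Section 1]{GRT}, see also \cite[Section 1]{MR}}]
Is every Besse contact form on the standard contact sphere $S^{2n-1}$ strictly contactomorphic to the boundary of an ellipsoid?
\end{question*}

We answer this question negatively. The counterexamples exist in all large dimensions and are convex.

\begin{thmintro}\label{thm:Besse}
For every $n\geq14$ there is a Besse star-shaped domain $W\subset\R^{2n}$ such that $\partial W$ is not strictly contactomorphic to the boundary of any ellipsoid, and the compact domain $W$ is not symplectomorphic to any ellipsoid. One can arrange in addition that
\begin{enumerate}[label=(\roman*)]
\item $W$ is strictly convex and arbitrarily $C^\infty$-close to the round ball;
\item the Reeb flow on $\partial W$ is smoothly conjugate to that of a rational ellipsoid.
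\end{enumerate}
\end{thmintro}

By (ii) and the theorem quoted above, $W$ has the same Ekeland--Hofer capacities as an ellipsoid. So neither these capacities nor the Reeb flow itself can classify Besse domains.

Theorem~\ref{thm:Besse} comes from a non-linear symmetry of projective space. We call a circle action on $\CP^{n-1}$ \emph{linear} if it is given by a homomorphism to $\PU(n)$.

\begin{thmintro}\label{thm:circle}
For every $n\geq14$ there is a Hamiltonian action of $\R/\Z$ on $(\CP^{n-1},\omega_{FS})$, with exactly $n$ fixed points, that is conjugate to a linear action by a diffeomorphism but is not conjugate to any linear action by a symplectomorphism. In fact, no symplectomorphism conjugates its time-$\frac1{48}$ map into $\PU(n)$.
\end{thmintro}

Non-linear \emph{smooth} circle actions on projective spaces go back to Petrie \cite{Pet}. Hamiltonian actions are much more constrained. On $\CP^2$ they are all symplectically conjugate to linear ones, by Karshon's classification \cite{Kar}. We refer to Tolman \cite{Tol} and McDuff \cite{McD} for dimension six and for the symplectic version of Petrie's problem. The action in Theorem~\ref{thm:circle} is smoothly linear, so the phenomenon is purely symplectic.

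The same construction yields flows with finitely many closed orbits. Katok's examples \cite{Kat} of such flows differ from ellipsoids dynamically. Ours do not.

\begin{thmintro}\label{thm:irrational}
For every $n\geq 14$ there are nondegenerate strictly convex domains $W\subset\R^{2n}$ with exactly $n$ simple closed orbits, such that the Reeb flow on $\partial W$ is smoothly conjugate to that of an irrational ellipsoid, while $\partial W$ is not strictly contactomorphic to the boundary of any ellipsoid.
\end{thmintro}

Our method needs orbits of different minimal periods, and it does not decide whether Zoll forms on the standard sphere are unique. That problem is tied to recognizing the symplectic manifold $\CP^{n-1}$; see \cite{Zhou} for recent progress. We also make no claim about Besse forms for $3\leq n\leq13$.

Here is an outline of the proof. The element of order $8$ in our Reeb flow fixes a $9$-sphere. The symplectic form splits one isotypic component of the normal bundle of this sphere into a positive and a negative part, both of complex rank two. For an ellipsoid the positive part has an invariant line subbundle. We destroy this property by regluing the positive part with a non-zero element of $\pi_6(\SU(2))$. The key step is to realize such an element by a \emph{compactly supported} $\Z_8$-equivariant symplectomorphism of a vector space. We obtain it as the commutator of two cotangent lifts of one equivariant diffeomorphism, taken with respect to two transverse polarizations.

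Several ingredients are borrowed. Commutators of maps with transverse supports are the basis of Milnor's construction of exotic spheres \cite{Mil}, which Casals, Keating and Smith \cite{CKS} carried over to a non-standard symplectic disc. Cotangent lifts were used to produce exotic symplectomorphisms by Dimitroglou Rizell and Evans \cite{DRE}. Our representation of $\Z_8$, and the surgery on an interval bundle over a lens space in Appendix~\ref{app:twist}, are modeled on the non-linear similarities of Cappell and Shaneson \cite{CS}.

\section{Preliminaries}

A diffeomorphism, or a map to a group, is \emph{supported} in a closed set if it is the identity outside that set. Families and isotopies are smooth. A family is \emph{compactly supported} if one compact set supports all of its members. We write $[a,b]=aba^{-1}b^{-1}$, $\Z_8=\Z/8\Z$ and $\zeta=e^{\pi i/4}$.

\subsection{Contact forms on the sphere}\label{subsec:forms}

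On $\C^n$, and likewise on any Hermitian vector space, let
\[
\lambda_0=\tfrac12\sum_j(x_j\,dy_j-y_j\,dx_j),\qquad \omega_0=d\lambda_0 .
\]
For $n\geq2$ put $S=\{\pi|z|^2=1\}$ and $\alpha_0=\lambda_0|_S$. The Reeb field $R_0$ of $\alpha_0$ generates the Hopf flow $z\mapsto e^{2\pi it}z$, and $d\alpha_0$ is the pullback of $\omega_{FS}$. A smooth function $F:S\to(0,\infty)$ defines the star-shaped domain
\[
W_F=\{rz:\ z\in S,\ 0\leq r\leq F(z)^{-1/2}\},
\]
and radial projection identifies $(\partial W_F,\lambda_0)$ with $(S,\alpha_0/F)$.

An \emph{ellipsoid} is a sublevel set of a positive definite quadratic form. Linear symplectic maps preserve $\lambda_0$, and up to such a map every ellipsoid is $W_F$ with $F=\pi\sum b_j|z_j|^2$. The Reeb flow of $\alpha_0/F$ is then the unitary flow $z_j\mapsto e^{2\pi ib_jt}z_j$. The following fact is standard.

\begin{lemma}\label{lem:Moser}
Two contact forms on $S$ that have the same differential and induce the same orientation are strictly contactomorphic. In particular, compact star-shaped domains that are symplectomorphic, smoothly up to the boundary, have strictly contactomorphic boundaries.
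\end{lemma}
\begin{proof}
Write the forms as $\alpha$ and $\alpha+dg$. For $s\in[0,1]$, the form $(\alpha+s\,dg)\wedge d\alpha^{n-1}$ is a convex combination of two positive volume forms. Hence $\alpha+s\,dg$ is a contact form. If $R_s$ is its Reeb field, the flow of $-gR_s$ pulls $\alpha+s\,dg$ back to $\alpha$. For the second statement, note that $\lambda_0$ induces the boundary orientation on the boundary of any star-shaped domain.
\end{proof}

\subsection{An obstruction to linearization}\label{subsec:obstruction}

Let $\alpha$ be a contact form on $S$, and let $\tau$ be a diffeomorphism with $\tau^*\alpha=\alpha$ and $\tau^{48}=\id$.

\begin{defin}
The pair $(\alpha,\tau)$ is \emph{linearizable} if there is a coorientation preserving contactomorphism $\Phi:(S,\ker\alpha)\to(S,\ker\alpha_0)$ such that $\Phi\tau\Phi^{-1}$ is unitary.
\end{defin}

Let $\Sigma$ be the fixed set of $\tau^6$, and let $\rho$ be the automorphism $d(\tau^6)$ of $TS|_\Sigma$. The isotypic component of $\rho$ with eigenvalues $\zeta^{\pm1}$ is
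\[
N=\ker\big(\rho^2-\sqrt2\,\rho+1\big)\subset TS|_\Sigma .
\]
It lies in $\ker\alpha$, because $\alpha\circ\rho=\alpha$. The map $I=\rho^2|_N$ is a complex structure on $N$, and $d\tau$ acts on $N$ commuting with $I$. We call a vector $\nu\in N$ \emph{positive} if
\[
d\alpha(\nu,I\nu)>0 .
\]
This is the usual Krein sign. Since $N\subset \ker\alpha$, it depends on $\alpha$ only through the cooriented contact structure.

\begin{lemma}\label{lem:obstruction}
Suppose that $(\alpha,\tau)$ is linearizable and that $N$ contains a positive vector. Then $N$ has a continuous, everywhere positive section $\nu$ such that the subbundle $\operatorname{span}_\R(\nu,I\nu)$ is invariant under $d\tau$.
\end{lemma}
\begin{proof}
The hypothesis and the conclusion are invariant under coorientation preserving contactomorphisms. So we may assume that $\alpha=\alpha_0$ and that $\tau$ is a diagonal unitary matrix. Then $N$ is the constant bundle spanned by the coordinate axes on which $\tau^6$ acts by $\zeta^{\pm1}$, and $I=\pm i$ on these axes. As there is a positive vector, some axis has eigenvalue $\zeta$. Take $\nu$ to be its basis vector.
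\end{proof}

\subsection{Commutators}

\begin{lemma}\label{lem:support}
Let $V$ be a Euclidean space and $B\subset V$ a closed ball. If $a,b$ are diffeomorphisms of $V\times V$ supported in $B\times V$ and $V\times B$ respectively, then $[a,b]$ is supported in the compact set
\[
(B\times B)\cup a(B\times B)\cup b(B\times B).
\]
In particular, a family of such pairs, with fixed $B$ and compact parameter space, has a compactly supported family of commutators.
\end{lemma}
\begin{proof}
Note that $a$ preserves $B\times V$ and $b$ preserves $V\times B$. Let $w$ lie outside the displayed set. If $w\in B\times V$, then $w$ and $a^{-1}w$ both lie in $B\times(V\setminus B)$. They are fixed by $b$, and so $[a,b]w=w$. If $w\in V\times B$, then in the same way $w$ and $b^{-1}w$ are fixed by $a$, and again $[a,b]w=w$. Otherwise $w$ is fixed by both maps.
\end{proof}

A compactly supported map $\R^k\to\SU(2)$ defines an element of $\pi_k(\SU(2))$. For $k=3$ this element is an integer, the degree.

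\begin{lemma}\label{lem:Samelson}
Let $A:\R^3\to\SU(2)$ be compactly supported, of degree $d$ not divisible by $3$. Then the compactly supported map
\[
\R^3\times\R^3\to\SU(2),\qquad (x,y)\mapsto[A(x),A(y)],
\]
is non-zero in $\pi_6(\SU(2))$.
\end{lemma}
\begin{proof}
Let $\iota$ generate $\pi_3(\SU(2))$. Up to sign, the map represents the Samelson product $\langle d\iota,d\iota\rangle=d^2\langle\iota,\iota\rangle$. It is classical that $\langle\iota,\iota\rangle$ generates $\pi_6(\SU(2))\cong\Z/12\Z$, see \cite{Jam,Bott}.
\end{proof}

\section{Equivariant diffeomorphisms can twist the normal bundle}

For $l\geq1$, let $\Z_8$ act orthogonally on the real vector space
\[
V_l=\R^3\oplus\R^l\oplus\C^2\oplus\C^2
\]
of dimension $11+l$, with generator
\[
\rho(x,u,v_1,v_2)=(x,\,-u,\,\zeta v_1,\,-\zeta v_2).
\]
The fixed subspace is $\R^3$. From now on, \emph{equivariant} means commuting with $\rho$.

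\begin{defin}
A \emph{twist of degree $d$} is a compactly supported equivariant diffeomorphism $f$ of $V_l$ that is given near $\R^3$ by
\[
f(x,u,v_1,v_2)=\big(x,\,u,\,A(x)v_1,\,A(x)^{-1}v_2\big),
\]
where $A:\R^3\to\SU(2)$ is smooth, compactly supported and of degree $d$.
\end{defin}

The $k$-th power of a twist of degree $d$ is a twist of degree $kd$. The next lemma is the only place where we use surgery theory. It is proved in Appendix~\ref{app:twist}.

\begin{lemma}\label{lem:twist}
The space $V_1$ admits a twist whose degree is a power of $2$.
\end{lemma}

\begin{prop}\label{prop:twist}
For every $l\geq1$, the space $V_l$ admits a twist whose degree is a power of $2$ and which is joined to the identity by a compactly supported, not necessarily equivariant, isotopy.
\end{prop}
\begin{proof}
Let $f$ be a twist of $V_l$ of degree $d$. For $e\in V_l$ let $f_{[e]}(q)=f(q-e)+e$. Then $\rho f_{[e]}\rho^{-1}=f_{[\rho e]}$.

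We first build a twist of $V_{l+1}=V_l\oplus\R$ of degree $2d$. Choose $e\in\R^l$ so long that the supports of $f_{[e]}$ and $f_{[-e]}$ are disjoint from each other and from $\R^3$. The maps
\[
g_s=f^2\,f_{[se]}^{-1}\,f_{[-se]}^{-1},\qquad s\in[0,1],
\]
commute with $\rho^2$. Moreover, $g_0=\id$ and $g_1$ is a twist of degree $2d$. Let $\mu:\R\to[0,1]$ be an even smooth function with compact support that equals $1$ near $0$. On $V_l\oplus\R$ consider the map
\[
(q,u')\mapsto
\begin{cases}
\big(g_{\mu(u')}(q),\,u'\big),&u'\geq0,\\
\big(\rho\, g_{\mu(u')}\,\rho^{-1}(q),\,u'\big),&u'\leq0 .
\end{cases}
\]
It is smooth because $g_1$ commutes with $\rho$, and it is equivariant because every $g_s$ commutes with $\rho^2$. So it is a twist of degree $2d$. By induction from Lemma~\ref{lem:twist}, every $V_l$ has a twist $f$ whose degree $d$ is a power of $2$.

To obtain the isotopy, recall that $\Z_8$ acts freely on $(\C^2\oplus\C^2)\setminus\{0\}$. Choose $e\in\C^2\oplus\C^2$ so long that the supports of the eight maps $f_{[\rho^je]}$ are disjoint from each other and from $\R^3$. The isotopy
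\[
f^8\,\prod_{j=0}^7f_{[s\rho^je]}^{-1},\qquad s\in[0,1],
\]
starts at the identity. At $s=1$ the factors of the product commute, and conjugation by $\rho$ permutes them. Hence the isotopy ends at a twist of degree $8d$.
\end{proof}

\section{An exotic equivariant symplectomorphism}

Fix $l\geq1$ and write $V=V_l$. We identify $V\times V=T^*V$ with the Hermitian space $V_\C=V\otimes_\R\C$ by $(q,p)\mapsto w=q+ip$, so that $\omega_0=dq\wedge dp$. The map $\rho$ acts on $V_\C$ as a unitary map. Denote its eigenspaces for the eigenvalues $1$, $\zeta$ and $\zeta^{-1}$ by
\[
E_0,\qquad E_+\qquad\text{and}\qquad E_- .
\]
Thus $E_0=\R^3\times\R^3$, and $E_+\oplus E_-$ is the complexification of the first summand $\C^2$ of $V$. The complexification of any matrix in $\SU(2)$ preserves $E_+$ and $E_-$. If $J$ is the original complex structure on that summand, then $v\mapsto v-iJv$ identifies the standard representation of $\SU(2)$ with $E_+$.

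The goal of this section is the following proposition.

\begin{prop}\label{prop:phi}
There is a compactly supported equivariant symplectomorphism $\phi$ of $V_\C$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{itm:derivative} It fixes $E_0$ pointwise. For $w\in E_0$, the derivative $d\phi(w)$ preserves $E_+$ and $E_-$, and acts on $E_+$ by a matrix $C(w)\in\SU(2)$. The compactly supported map $C:E_0\to\SU(2)$ is non-zero in $\pi_6(\SU(2))$.
\item\label{itm:loop} There is a compactly supported family of symplectomorphisms $\psi_{s,\theta}$, for $s\in[0,1]$ and $\theta\in\R/\Z$, such that
\[
\psi_{0,\theta}=\id,\qquad\psi_{1,\theta}=\phi,\qquad\psi_{s,\theta+1/8}=\rho^{-1}\psi_{s,\theta}\,\rho .
\]
\item\label{itm:smooth} There is a compactly supported isotopy of equivariant diffeomorphisms $\phi_s$ with $\phi_0=\id$ and $\phi_1=\phi$.
\end{enumerate}
\end{prop}

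Property \ref{itm:derivative} will make our contact forms exotic. Property \ref{itm:loop} will keep the contact structure standard, and property \ref{itm:smooth} will keep the Reeb flow standard.

A diffeomorphism $f$ of $V$ has two cotangent lifts,
\[
\hat f(q,p)=\big(f(q),\ df(q)^{-\top}p\big),\qquad
\check f(q,p)=\big(df(p)^{-\top}q,\ f(p)\big),
\]
where $-\top$ denotes the inverse transpose. They are conjugate by the anti-symplectic swap $(q,p)\mapsto(p,q)$, and both are symplectic. Both constructions commute with conjugation by $\rho$. If $f$ is supported in a ball $B$, the lifts are supported in $B\times V$ and $V\times B$ respectively.

\begin{lemma}\label{lem:untwist}
Let $f$ be a compactly supported equivariant diffeomorphism of $V$. Then $\hat f$ is isotopic to $f^2\times\id$ through equivariant diffeomorphisms supported in $B'\times V$, for some ball $B'$.
\end{lemma}
\begin{proof}
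Write $\sim$ for the relation of being joined by such an isotopy. It is compatible with composition. For $m:V\to\operatorname{GL}(V)$ let $\Gamma_m(q,p)=(q,m(q)p)$. The path $df\,(df^\top df)^{-s}$, $s\in[0,1]$, joins $df$ to $df^{-\top}$, and therefore
\[
\hat f=(f\times\id)\circ\Gamma_{df^{-\top}}\sim(f\times\id)\circ\Gamma_{df}.
\]
It remains to show that $\Gamma_{df}\sim f\times\id$.

Let $B$ be a closed ball about the origin that supports $f$, and put $g(q)=f(q)-q$. Define
\[
a_1(q,p)=\big(f(q),\,p+g(q)\big),\qquad a_3(q,p)=\big(q,\,p-g(q)\big).
\]
Scaling $g$ to zero in these formulas shows that $a_1\sim f\times\id$ and $a_3\sim\id$. Let $\kappa$ be a compactly supported $\rho$-invariant function on $V\times V$ that equals $1$ near $B\times2B$. Let $a_2\sim\id$ be the time-one map of
\[
\dot q=-\kappa(q,p)\,p,\qquad\dot p=0 .
\]
Then $a:=a_3a_2a_1\sim f\times\id$. Near $B\times\{0\}$ we have
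\[
a(q,p)=\big(q-p,\ p+g(q)-g(q-p)\big),
\]
and near $(V\setminus B)\times\{0\}$ we have $a=a_2$. Writing $a=(a',a'')$, we find in both cases that
\[
a(q,0)=(q,0)\qquad\text{and}\qquad\partial_pa''(q,0)=df(q).
\]
Now conjugate $a$ by dilations of $p$. This gives the diffeomorphisms
\[
(q,p)\mapsto\big(a'(q,sp),\ s^{-1}a''(q,sp)\big),\qquad s\in(0,1].
\]
They are equivariant and are supported in one set $B'\times V$. The family extends smoothly to $s=0$, where it equals $\Gamma_{df}$. Hence $\Gamma_{df}\sim a\sim f\times\id$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:phi}]
Let $f$ be a twist as in Proposition~\ref{prop:twist}, with associated map $A$, and set
\[
\phi=[\hat f,\check f\,].
\]
This is an equivariant symplectomorphism. It has compact support by Lemma~\ref{lem:support}.

\ref{itm:derivative} Let $(x,y)\in E_0=\R^3\times\R^3$. Near $\R^3$ the map $f$ preserves the $\R^3$-coordinate, so $df(q)^{-\top}y=y$ for all $q$ near $\R^3$. Also, $df(x)$ is orthogonal. It follows that
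\[
\hat f(x,y)=(x,y)\qquad\text{and}\qquad d\hat f(x,y)=df(x)\times df(x).
\]
So $d\hat f(x,y)$ acts on $E_+\oplus E_-$ as the complexification of $A(x)$. Symmetrically, $\check f$ fixes $(x,y)$, and $d\check f(x,y)$ acts on $E_+\oplus E_-$ as the complexification of $A(y)$. Therefore $C(x,y)=[A(x),A(y)]$. The degree of $A$ is a power of $2$, so Lemma~\ref{lem:Samelson} applies.

\ref{itm:loop} Let $f_r$, $r\in[0,1]$, be a compactly supported isotopy from $\id$ to $f$. Choose a smooth function $\mu:[0,\frac18]\to[0,1]$ that vanishes near the endpoints and equals $1$ on $[\frac1{32},\frac3{32}]$. Define $f_{s,\theta}$ by
\[
f_{s,\theta}=f_{1-(1-s)\mu(\theta)}\quad\text{for }\theta\in[0,\tfrac18],\qquad f_{s,\theta+1/8}=\rho^{-1}f_{s,\theta}\,\rho .
\]
For $\theta$ near $\frac18\Z$ this equals the equivariant map $f$, so the family is well defined and smooth. It is $1$-periodic in $\theta$. Put
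\[
\psi_{s,\theta}=\big[\hat f_{s,\theta},\ \check f_{s,\theta+1/16}\big].
\]
This family is compactly supported by Lemma~\ref{lem:support}. It has the required behavior under $\theta\mapsto\theta+\frac18$, and $\psi_{1,\theta}=\phi$. For every $\theta$, one of the numbers $\theta$ and $\theta+\frac1{16}$ lies in $[\frac1{32},\frac3{32}]+\frac18\Z$. So at $s=0$ one entry of the commutator is the identity, and $\psi_{0,\theta}=\id$.

\ref{itm:smooth} Lemma~\ref{lem:untwist} gives an equivariant isotopy from $f^2\times\id$ to $\hat f$ supported in $B'\times V$. Its conjugate by the swap is an equivariant isotopy from $\id\times f^2$ to $\check f$ supported in $V\times B'$. Let $\phi_s$ be the commutator of these two isotopies. It is compactly supported by Lemma~\ref{lem:support}. It ends at $\phi$ and starts at $[f^2\times\id,\,\id\times f^2]=\id$.
\end{proof}

\section{A non-linearizable circle action on the sphere}

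We now insert $\phi$ into a linear circle action.

\begin{setup}\label{setup:weights}
Let $n\geq14$ and $l=n-13$. Write $\C^n=\C^2\oplus V_\C$, with points $z=(z_1,z_2,w)$. Choose unitary coordinates $z_3,\dots,z_n$ on $V_\C$ in which $\rho$ is diagonal.
\begin{enumerate}
\item Assign to $z_1$ and $z_2$ the weights $a_1=16$ and $a_2=24$. Assign weights $a_j$ to the other coordinates according to the eigenvalue of $\rho$:
\[
\begin{array}{c|c|c|c|c|c|c}
\text{eigenvalue}&1&\zeta&\zeta^3&\zeta^5&\zeta^7&-1\\ \hline
\text{weights}&48,\,96,\,144&1,\,9&3,\,11&5,\,13&7,\,15&4,\,12,\dots,8l-4
\end{array}
\]
The $n$ weights are distinct.
\item Let $U^\theta z=(e^{2\pi ia_j\theta}z_j)_j$ for $\theta\in\R/\Z$. Let $X$ be the vector field on $S$ that generates this action, and let
\[
K=\alpha_0(X)=\pi\sum_ja_j|z_j|^2 .
\]
\item Let $\tau=U^{1/48}$. The weights are chosen so that $\tau^6=U^{1/8}=\id_{\C^2}\oplus\rho$.
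\end{enumerate}
\end{setup}

\begin{prop}\label{prop:sphere}
There is a diffeomorphism $D$ of $S$, commuting with the Hopf flow, such that the contact form $\alpha_1=D^*\alpha_0$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{itm:invariant} It is invariant under every $U^\theta$, and $\alpha_1(X)=K$.
\item\label{itm:nonlinear} The pair $(\alpha_1,\tau)$ is not linearizable.
\end{enumerate}
\end{prop}

The map $D$ will be supported in an action-angle chart, which we describe first. Choose $0<\delta<\pi^{-1/2}$ so small that, on $S\cap\{|w|<\delta\}$,
\begin{equation}\label{eq:delta}
K<17\ \text{ where }z_2=0,\qquad K>23\ \text{ where }z_1=0 .
\end{equation}
The open set
\[
\cO=\{z\in S:\ 17<K(z)<23,\ |w|<\delta\}
\]
is invariant under the Hopf flow and under $U^\theta$. For fixed $w$, the function $K$ on $S$ is an increasing affine function of $|z_2|^2$. So for $17<h<23$ and $|w|<\delta$ there are unique $r_1,r_2>0$ with $(r_1,r_2,w)\in S$ and $K(r_1,r_2,w)=h$. They are smooth functions of $h$ and $|z_3|^2,\dots,|z_n|^2$. Define
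\begin{gather*}
\Pi:(\R/\Z)^2\times(17,23)\times\{|w|<\delta\}\to\cO,\\
\Pi(t,\theta,h,w)=e^{2\pi it}\,U^\theta(r_1,r_2,w).
\end{gather*}

\begin{lemma}\label{lem:chart}
The map $\Pi$ is an $8$-fold covering whose deck group is generated by
\[
\gamma(t,\theta,h,w)=(t,\ \theta+\tfrac18,\ h,\ \rho^{-1}w).
\]
The pullback $\Pi^*\alpha_0$ is the form $\beta=dt+h\,d\theta+\lambda_0$, where $\lambda_0$ is the Liouville form of $V_\C$.
\end{lemma}
\begin{proof}
The arguments of the first two coordinates of $\Pi$ are $2\pi(t+16\theta)$ and $2\pi(t+24\theta)$. The endomorphism $(t,\theta)\mapsto(t+16\theta,\,t+24\theta)$ of the torus is surjective, and its kernel is generated by $(0,\frac18)$. Since $U^{1/8}=\id\oplus\rho$, the first claim follows.

The form $\Pi^*\alpha_0$ is invariant under translations in $t$ and $\theta$. Its values on $\partial_t$ and $\partial_\theta$ are $\alpha_0(R_0)=1$ and $\alpha_0(X)=h$. On the slice $t=\theta=0$ the coordinates $z_1,z_2$ are real, so it restricts there to the Liouville form of $V_\C$.
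\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sphere}]
\emph{Construction of $D$.} Take $\phi$, $\psi_{s,\theta}$ and $\phi_s$ from Proposition~\ref{prop:phi}. For each $\theta$, the isotopy $s\mapsto\psi_{s,\theta}$ is generated by a unique compactly supported Hamiltonian $H_{s,\theta}$, with the convention $\iota_{\dot w}\omega_0=-dH_{s,\theta}$. It is smooth in all variables, and by uniqueness
\begin{equation}\label{eq:H_periodic}
H_{s,\theta+1/8}=H_{s,\theta}\circ\rho .
\end{equation}
Conjugating all these maps by the dilation $w\mapsto cw$ preserves the conclusions of Proposition~\ref{prop:phi}, and replaces $H_{s,\theta}(w)$ by $c^2H_{s,\theta}(w/c)$. Taking $c>0$ small, we may assume that the maps and the Hamiltonians are supported in $\{|w|\leq\delta/2\}$ and that
\begin{equation}\label{eq:H_small}
|\partial_\theta H_{s,\theta}|\leq1 .
\end{equation}

We regard $\beta$ and $\gamma$ as defined on all of $(\R/\Z)^2\times\R\times V_\C$. Fix a smooth function $\chi:\R\to[0,1]$ that equals $0$ on $(-\infty,19]$ and $1$ on $[20,\infty)$. Put $F_s=\chi(h)H_{s,\theta}(w)$, and define a vector field $Z_s$ by
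\[
\beta(Z_s)=F_s,\qquad\iota_{Z_s}d\beta=-dF_s .
\]
Explicitly,
\[
\dot\theta=\chi'H_{s,\theta},\qquad\dot h=-\chi\,\partial_\theta H_{s,\theta},\qquad\iota_{\dot w}\omega_0=-\chi\,d_wH_{s,\theta},\qquad\dot t=F_s-h\dot\theta-\lambda_0(\dot w).
\]
This field is bounded, so its time-one map $\Psi$ is a diffeomorphism. The map $\Psi$ preserves $\beta$. It commutes with translations in $t$ and, by \eqref{eq:H_periodic}, with $\gamma$. It is the identity where $h\leq19$ or $|w|\geq\delta/2$.

By \eqref{eq:H_small}, a trajectory that starts in $\{h\geq21\}$ remains in $\{h\geq20\}$ for $s\in[0,1]$. There $\chi=1$ and $\theta$ is constant. So on $\{h\geq21\}$,
\[
\Psi(t,\theta,h,w)=\big(t+\sigma,\ \theta,\ h+\eta,\ \phi(w)\big),
\]
where $\sigma$ and $\eta$ are real functions of $(\theta,w)$ that vanish for $|w|\geq\delta/2$. The identity $\Psi^*\beta=\beta$ reads
\[
d\sigma+\eta\,d\theta=\lambda_0-\phi^*\lambda_0 .
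\]
Thus $d_w\sigma$ does not depend on $\theta$. As $\sigma$ vanishes for large $w$, it is a function of $w$ alone, and then $\eta=0$. Moreover $\sigma\circ\rho=\sigma$, because $\lambda_0-\phi^*\lambda_0$ is $\rho$-invariant.

Now define a second diffeomorphism by
\[
\Xi(t,\theta,h,w)=\big(t+\chi(h)\sigma(w),\ \theta,\ h,\ \phi_{\chi(h)}(w)\big).
\]
It commutes with $\gamma$ and with translations in both $t$ and $\theta$. It agrees with $\Psi$ where $h\leq19$, where $h\geq21$ and where $|w|\geq\delta/2$. Therefore $\Psi^{-1}\Xi$ is supported in $\{19\leq h\leq21,\ |w|\leq\delta/2\}$, and it descends under $\Pi$ to a compactly supported diffeomorphism of $\cO$. Let $D$ be its extension to $S$ by the identity. Then $D$ commutes with the Hopf flow. Since $\Psi$ preserves $\beta$, the form $\alpha_1=D^*\alpha_0$ satisfies
\begin{equation}\label{eq:alpha1}
\Pi^*\alpha_1=\Xi^*\beta,\qquad\text{and}\qquad\alpha_1=\alpha_0\ \text{ near }S\setminus\cO .
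\end{equation}

\smallskip
\emph{Proof of \ref{itm:invariant}.} The map $\Xi$ commutes with translations in $\theta$ and preserves $h$. Hence $\Xi^*\beta$ is invariant under these translations, and $(\Xi^*\beta)(\partial_\theta)=h$. Now use \eqref{eq:alpha1}.

\smallskip
\emph{Proof of \ref{itm:nonlinear}.} In the notation of Section~\ref{subsec:obstruction},
\[
\Sigma=S\cap(\C^2\oplus E_0),\qquad N=\Sigma\times(E_+\oplus E_-),\qquad I=\pm i\ \text{ on }E_\pm .
\]
For $\nu=\nu_++\nu_-\in E_+\oplus E_-$ we have
\begin{equation}\label{eq:Krein}
\omega_0(\nu,I\nu)=|\nu_+|^2-|\nu_-|^2 .
\end{equation}
In particular, $N$ contains positive vectors for $\alpha_1$ over $\Sigma\setminus\cO$. Consider the topological $7$-disc
\[
\Delta=\{(z_1,z_2,w)\in\Sigma:\ z_1,z_2\in[0,\infty)\}.
\]
Its boundary is a $6$-sphere, the union of the two hemispheres $\Delta_j=\Delta\cap\{z_j=0\}$, $j=1,2$. Each of them is parametrized by $w$ in the ball $\{\pi|w|^2\leq1\}$ of $E_0$.

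For $z=(z_1,z_2,w)\in\Delta$ define
\[
M(z)=d\phi_{\chi(K(z))}(w)\big|_{E_+\oplus E_-} .
\]
Since $\phi_s$ is equivariant and $w\in E_0$, the map $d\phi_s(w)$ commutes with $\rho$. So $M(z)$ is a real linear automorphism of $E_+\oplus E_-$ that commutes with $I$ and depends continuously on $z$. We claim that
\begin{equation}\label{eq:form_on_N}
(d\alpha_1)_z(\nu,\nu')=\omega_0\big(M(z)\nu,\,M(z)\nu'\big)\qquad\text{for }z\in\Delta,\ \ \nu,\nu'\in E_+\oplus E_- .
\end{equation}
If $z\notin\cO$, then $M(z)$ is either the identity or the restriction of the symplectic map $d\phi(w)$, and both sides equal $\omega_0(\nu,\nu')$. If $z\in\cO$, then $z=\Pi(0,0,h,w)$ with $h=K(z)$. The derivatives of $r_1$ and $r_2$ in the direction $\nu$ vanish at this point, so $d\Pi(0,0,0,\nu)=\nu$. The vector $d\Xi(0,0,0,\nu)$ has vanishing $\theta$- and $h$-components, and its $w$-component is $M(z)\nu$. Since $d\beta=dh\wedge d\theta+\omega_0$, the claim follows from \eqref{eq:alpha1}.

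By \eqref{eq:delta} and Proposition~\ref{prop:phi}\ref{itm:derivative}, for $z\in\partial\Delta$ the map $M(z)$ preserves $E_+$ and $E_-$, and it acts on $E_+$ by
\[
\bar C(z)=
\begin{cases}
C(w),&z\in\Delta_1,\\
1,&z\in\Delta_2 .
\end{cases}
\]
The support of $C$ lies in the interior of $\Delta_1$. So, again by Proposition~\ref{prop:phi}\ref{itm:derivative}, the map $\bar C:\partial\Delta\to\SU(2)$ is not null-homotopic.

Suppose now that $(\alpha_1,\tau)$ is linearizable, and let $\nu$ be the section given by Lemma~\ref{lem:obstruction}. By \eqref{eq:Krein} and \eqref{eq:form_on_N}, positivity of $\nu$ implies that $(M\nu)_+$ vanishes nowhere on $\Delta$. Its restriction to the boundary,
\begin{equation}\label{eq:null}
\bar C\,\nu_+:\partial\Delta\to E_+\setminus\{0\},
\end{equation}
is therefore null-homotopic. In particular $\nu_+$ vanishes nowhere on $\partial\Delta$.

The weights on $E_0$ are divisible by $48$. Hence $\tau^2=U^{1/24}$ fixes $\Delta_1$ pointwise, and $\tau^3=U^{1/16}$ fixes $\Delta_2$ pointwise. So for $z\in\Delta_1$, the invariance of $\operatorname{span}_\R(\nu,I\nu)$ gives $\tau^2\nu(z)=(b+b'I)\nu(z)$ for some $b,b'\in\R$. Projecting to $E_+$, we see that $\nu_+(z)$ is an eigenvector of $\tau^2$. In the same way, $\nu_+(z)$ is an eigenvector of $\tau^3$ for $z\in\Delta_2$. The weights $1$ and $9$ on $E_+$ are distinct both modulo $24$ and modulo $16$. Thus, for every $z\in\partial\Delta$, the non-zero vector $\nu_+(z)$ lies on one of the two coordinate axes of $E_+$. By connectedness it is always the same axis. So on $\partial\Delta$ we can write $\nu_+=k\,e$, with a constant unit vector $e$ and a continuous function $k:\partial\Delta\to\C\setminus\{0\}$.

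The function $k$ is null-homotopic, because $\partial\Delta$ is a $6$-sphere. Since \eqref{eq:null} is null-homotopic, so is $z\mapsto\bar C(z)e$. But evaluation at $e$ is a homotopy equivalence $\SU(2)\to E_+\setminus\{0\}$. Hence $\bar C$ is null-homotopic, which is a contradiction.
\end{proof}

\section{Proofs of the main Theorems}

We keep the notation of Proposition~\ref{prop:sphere} and put $K'=K\circ D^{-1}$. This is a positive smooth function on $S$ that is invariant under the Hopf flow. For $\epsilon>0$ let
\[
W(\epsilon)=W_{1+\epsilon K'} .
\]
As $\epsilon\to0$ these domains converge to the round ball in $C^\infty$. In particular they are strictly convex for small $\epsilon$.

\begin{lemma}\label{lem:domains}
The Reeb flow on $\partial W(\epsilon)$ is smoothly conjugate to the flow
\[
z_j\mapsto e^{2\pi i(1+\epsilon a_j)t}z_j
\]
of the ellipsoid $W_{1+\epsilon K}$. If $\epsilon$ is irrational, or $\epsilon=\frac1{48k}$ with $k\in\N$, then $\partial W(\epsilon)$ is not strictly contactomorphic to the boundary of any ellipsoid.
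\end{lemma}
\begin{proof}
The map $D$ pulls $\alpha_0/(1+\epsilon K')$ back to $\alpha_1/(1+\epsilon K)$. Since $D$ commutes with the Hopf flow, $R_0$ preserves $\alpha_1$ and $\alpha_1(R_0)=1$. Together with Proposition~\ref{prop:sphere}\ref{itm:invariant}, this shows that $R_0+\epsilon X$ preserves the form $\alpha_1/(1+\epsilon K)$, and that this form takes the value $1$ on it. So $R_0+\epsilon X$ is its Reeb field. This proves the first claim.

At an integer time $k$, the flow of $R_0+\epsilon X$ equals $U^{k\epsilon}$. If $\epsilon=\frac1{48k}$, this map is $\tau$. If $\epsilon$ is irrational, $\tau$ is a limit of such maps. Suppose that $\partial W(\epsilon)$ is strictly contactomorphic to the boundary of an ellipsoid. By Section~\ref{subsec:forms}, there is then a coorientation preserving contactomorphism $\Phi:(S,\ker\alpha_1)\to(S,\ker\alpha_0)$ that conjugates the flow of $R_0+\epsilon X$ to a unitary flow. A limit of unitary maps is unitary, so in both cases $\Phi\tau\Phi^{-1}$ is unitary. This contradicts Proposition~\ref{prop:sphere}\ref{itm:nonlinear}.
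\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Besse}]
Take $W=W(\frac1{48k})$ with $k$ large. By Lemma~\ref{lem:domains} its Reeb flow is conjugate to that of a rational ellipsoid, so $W$ is Besse. By the same lemma, $\partial W$ is not strictly contactomorphic to the boundary of any ellipsoid. Lemma~\ref{lem:Moser} then shows that $W$ is not symplectomorphic to any ellipsoid.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
The circle action $DU^\theta D^{-1}$ preserves $\alpha_0$, and $\alpha_0$ takes the value $K'$ on its generator. So it descends to a Hamiltonian action on $(\CP^{n-1},\omega_{FS})$ with Hamiltonian $K'$. The map $D$ descends to a diffeomorphism of $\CP^{n-1}$, which conjugates the linear action with weights $a_j$ to this action. The weights are distinct, so there are exactly $n$ fixed points.

Suppose that a symplectomorphism conjugates the time-$\frac1{48}$ map into $\PU(n)$. Over a simply connected base, a circle bundle with connection is determined by its curvature. Hence the symplectomorphism lifts to a diffeomorphism $\Phi$ of $S$ that preserves $\alpha_0$. The map $(\Phi D)\tau(\Phi D)^{-1}$ preserves $\alpha_0$ and covers an element of $\PU(n)$. It therefore differs from a unitary map by a constant phase, and so it is unitary. Since $(\Phi D)^*\alpha_0=\alpha_1$, this contradicts Proposition~\ref{prop:sphere}\ref{itm:nonlinear}.
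\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irrational}]
Take $W=W(\epsilon)$ with $\epsilon$ small and irrational. As the $a_j$ are distinct integers, the frequencies $1+\epsilon a_j$ have pairwise irrational ratios. So the linear flow in Lemma~\ref{lem:domains} has exactly $n$ simple closed orbits, and all their iterates are nondegenerate. These properties are invariant under smooth conjugacy, and the theorem follows from that lemma.
\end{proof}

\newpage
\appendix
\section{Existence of a twist}\label{app:twist}

This appendix proves the following statement.

\begin{lemma*}[Lemma~\ref{lem:twist}]
The space $V_1=\R^3\oplus\R\oplus\C^2\oplus\C^2$ admits a twist whose degree is a power of $2$.
\end{lemma*}

We use two standard facts from surgery theory.
\begin{enumerate}[label=(S\arabic*)]
\item\label{itm:sequence} Let $P$ be a compact connected smooth manifold with fundamental group $\pi$ and orientation character $w_1$. Let $Y=[0,1]^k\times P$, where $k\geq1$ and $m=\dim Y\geq6$. A simple homotopy equivalence $Y\to Y$ that is a diffeomorphism near the boundary defines an element of the smooth structure set $\mathcal S^s_\partial(Y)$. This element is trivial exactly when the map is homotopic, relative to a neighborhood of the boundary, to a diffeomorphism. Juxtaposition along the first coordinate makes $\mathcal S^s_\partial(Y)$ a group, and there is an exact sequence of groups
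\[
L^s_{m+1}(\Z\pi,w_1)\longrightarrow\mathcal S^s_\partial(Y)\longrightarrow[Y/\partial Y,\,G/O].
\]
The space $G/O$ is simply connected and has finitely generated homotopy groups. See \cite[Chapters 10 and 17A]{WallBook}.
\item\label{itm:Lgroups} If $\pi$ is finite and $j$ is odd, then $L^s_j(\Z\pi,w_1)$ is a finite $2$-group for every $w_1$. See \cite{WallVI,HT}. We only need this for $\pi=\Z_8$.
\end{enumerate}

The group $\Z_8$ acts freely on the unit sphere $S^7\subset\C^2\oplus\C^2$. We will apply these facts to the non-orientable $8$-manifold
\[
P=\big([-1,1]\times S^7\big)/\Z_8,\qquad\text{where}\quad\rho(u,v)=(-u,\rho v).
\]

\begin{lemma}\label{lem:acyclic}
For every finitely generated abelian group $\Lambda$, the cohomology $H^*(P,\partial P;\Lambda)$ with untwisted coefficients is a finite $2$-group.
\end{lemma}
\begin{proof}
After inverting $2$, the transfer identifies this group with the $\rho$-invariant part of
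\[
H^*\big([-1,1]\times S^7,\ \{\pm1\}\times S^7;\ \Lambda[\tfrac12]\big).
\]
The map $\rho$ reverses the interval and is homotopic to the identity on $S^7$. So it acts by $-1$, and the invariant part is zero. Since $H^*(P,\partial P;\Lambda)$ is finitely generated, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:twist}]
\emph{Step 1: a model that is linear in $v=(v_1,v_2)$.} Let $Q=[0,1]^3$. Let $A:\R^3\to\SU(2)$ be a smooth map of degree one supported in the interior of $Q$. Let $\vartheta:\R\to\R$ be a smooth odd function that vanishes near $0$ and equals $\pi/2$ on $[\frac12,\infty)$. Using $2\times2$ blocks, define unitary matrices
\[
O(u)=\begin{pmatrix}\cos\vartheta(u)&-\sin\vartheta(u)\\ \sin\vartheta(u)&\cos\vartheta(u)\end{pmatrix},\qquad
T(x,u)=\begin{pmatrix}A(x)&0\\0&1\end{pmatrix}O(u)\begin{pmatrix}1&0\\0&A(x)^{-1}\end{pmatrix}O(u)^{-1}.
\]
For $u$ near $0$ we have $T(x,u)=\operatorname{diag}(A(x),A(x)^{-1})$. If $|u|\geq\frac12$ or $A(x)=1$, then $T(x,u)=1$. Conjugation by $\operatorname{diag}(\zeta,-\zeta)$ fixes block diagonal matrices and takes $O(u)$ to $O(-u)$. So it takes $T(x,u)$ to $T(x,-u)$, and
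\[
b(x,u,v)=\big(x,\,u,\,T(x,u)v\big)
\]
is an equivariant diffeomorphism of $V_1$. It has all the properties of a twist except that its support is unbounded in $v$. Its restriction to $\{|v|=1\}$ induces a diffeomorphism $\bar b$ of $Q\times P$ that is the identity near the boundary.

We may replace $A$ by the juxtaposition of $2^j$ copies of $A$ along the first coordinate of $Q$. This multiplies the degree by $2^j$, and replaces $\bar b$ by the juxtaposition of $2^j$ copies of $\bar b$. We will make such a replacement twice, in order to cut off $b$.

\smallskip
\emph{Step 2: a homotopy from $\bar b$ to the identity.} Let $\mathcal E$ be the space of continuous equivariant maps $[-1,1]\times S^7\to S^7$ that agree with the projection on $\{\pm1\}\times S^7$. We take the projection as base point. This is the space of sections of an $S^7$-bundle over $P$ with prescribed values over $\partial P$. By obstruction theory, $\pi_3(\mathcal E)$ has a finite filtration whose successive quotients are subquotients of the groups
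\[
H^j\big(P,\partial P;\pi_{j+3}(S^7)\big).
\]
The coefficients are untwisted, because $\rho$ is homotopic to the identity on $S^7$. By Lemma~\ref{lem:acyclic}, $\pi_3(\mathcal E)$ is a finite $2$-group.

The map that sends $x\in Q$ to $(u,v)\mapsto T(x,u)v$ represents an element of $\pi_3(\mathcal E)$. After a replacement as in Step 1, this element is zero. Let $e_s(x)\in\mathcal E$, $s\in[0,1]$, be a null-homotopy relative to $\partial Q$. On the $12$-manifold $Y=Q\times[0,1]\times P$ define
\[
\Theta\big(x,s,[u,v]\big)=\big(x,\ s,\ [u,\,e_s(x)(u,v)]\big).
\]
Using collars, we may choose the null-homotopy so that $\Theta$ is $\bar b$ on each slice near $s=0$, and is the identity near the rest of $\partial Y$.

\smallskip
\emph{Step 3: from a homotopy to a diffeomorphism.} Replacing $e_s$ by $e_{\max(s,r)}$, $r\in[0,1]$, gives a free homotopy from $\Theta$ to the identity. So $\Theta$ is a simple homotopy equivalence, and it defines an element of $\mathcal S^s_\partial(Y)$.

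The space $Y/\partial Y$ is the fourth suspension of $P/\partial P$. By obstruction theory and Lemma~\ref{lem:acyclic}, $[Y/\partial Y,G/O]$ is a finite $2$-group. By \ref{itm:Lgroups}, so is $L^s_{13}(\Z[\Z_8],w_1)$. Hence $\mathcal S^s_\partial(Y)$ is a finite $2$-group, by \ref{itm:sequence}. We make a second replacement as in Step 1, and juxtapose the same number of copies of $\Theta$, so that the class of $\Theta$ becomes trivial. Then $\Theta$ is homotopic to a diffeomorphism, relative to a neighborhood of $\partial Y$.

\smallskip
\emph{Step 4: cutting off $b$.} The formula for $\Theta$ defines an equivariant lift to the cover $Q\times[0,1]\times[-1,1]\times S^7$. Lift the homotopy of Step 3, starting from this map. It ends at an equivariant diffeomorphism $\Theta'$ of the cover, which is $b$ on each slice near $s=0$ and is the identity near the rest of the boundary. The map $(x,s,u,v)\mapsto(x,u,(1+s)v)$ identifies the cover with the shell
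\[
\{(x,u,v)\in V_1:\ x\in Q,\ |u|\leq1,\ 1\leq|v|\leq2\}.
\]
Since $b$ is linear in $v$, the diffeomorphism $\Theta'$ of the shell agrees with $b$ near $\{|v|=1\}$. Define $f$ to be $b$ on $\{|v|\leq1\}$, to be $\Theta'$ on the shell, and to be the identity elsewhere. Then $f$ is a twist. Its degree is that of $A$, which is a power of $2$.
\end{proof}

\begin{thebibliography}{GGM21}

\bibitem[Bot60]{Bott} R.~Bott, \emph{A note on the Samelson product in the classical groups}, Comment. Math. Helv. \textbf{34} (1960), 249--256.

\bibitem[CS81]{CS} S.~Cappell and J.~Shaneson, \emph{Non-linear similarity}, Ann. of Math. \textbf{113} (1981), 315--355.

\bibitem[CKS18]{CKS} R.~Casals, A.~Keating and I.~Smith, \emph{Symplectomorphisms of exotic discs}, J. \'Ec. polytech. Math. \textbf{5} (2018), 289--316.

\bibitem[CM20]{CGM} D.~Cristofaro-Gardiner and M.~Mazzucchelli, \emph{The action spectrum characterizes closed contact 3-manifolds all of whose Reeb orbits are closed}, Comment. Math. Helv. \textbf{95} (2020), 461--481.

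\bibitem[DE15]{DRE} G.~Dimitroglou Rizell and J.~D.~Evans, \emph{Exotic spheres and the topology of symplectomorphism groups}, J. Topol. \textbf{8} (2015), 586--602.

\bibitem[GGM21]{GGM} V.~Ginzburg, B.~G\"urel and M.~Mazzucchelli, \emph{On the spectral characterization of Besse and Zoll Reeb flows}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire \textbf{38} (2021), 549--576.

\bibitem[GRT25]{GRT} J.~Gutt, V.~G.~B.~Ramos and S.~Tanny, \emph{Periodicity characterization by capacities for star-shaped domains}, arXiv preprint, November 2025.

\bibitem[HT00]{HT} I.~Hambleton and L.~Taylor, \emph{A guide to the calculation of the surgery obstruction groups for finite groups}, in Surveys on Surgery Theory, Vol.~1, Ann. of Math. Stud. \textbf{145}, Princeton Univ. Press, 2000, 225--274.

\bibitem[Jam57]{Jam} I.~M.~James, \emph{Multiplication on spheres. II}, Trans. Amer. Math. Soc. \textbf{84} (1957), 545--558.

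\bibitem[Kar99]{Kar} Y.~Karshon, \emph{Periodic Hamiltonian flows on four dimensional manifolds}, Mem. Amer. Math. Soc. \textbf{141} (1999), no.~672.

\bibitem[Kat73]{Kat} A.~Katok, \emph{Ergodic perturbations of degenerate integrable Hamiltonian systems}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{37} (1973), 539--576.

\bibitem[MR23]{MR} M.~Mazzucchelli and M.~Radeschi, \emph{On the structure of Besse convex contact spheres}, Trans. Amer. Math. Soc. \textbf{376} (2023), 2125--2153.

\bibitem[McD09]{McD} D.~McDuff, \emph{Some 6-dimensional Hamiltonian $S^1$-manifolds}, J. Topol. \textbf{2} (2009), 589--623.

\bibitem[Mil59]{Mil} J.~Milnor, \emph{Differentiable structures on spheres}, Amer. J. Math. \textbf{81} (1959), 962--972.

\bibitem[Pet72]{Pet} T.~Petrie, \emph{Smooth $S^1$ actions on homotopy complex projective spaces and related topics}, Bull. Amer. Math. Soc. \textbf{78} (1972), 105--153.

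\bibitem[Tol10]{Tol} S.~Tolman, \emph{On a symplectic generalization of Petrie's conjecture}, Trans. Amer. Math. Soc. \textbf{362} (2010), 3963--3996.

\bibitem[Ust99]{Ust} I.~Ustilovsky, \emph{Infinitely many contact structures on $S^{4m+1}$}, Internat. Math. Res. Notices (1999), no.~14, 781--791.

\bibitem[Wal76]{WallVI} C.~T.~C.~Wall, \emph{Classification of Hermitian forms. VI. Group rings}, Ann. of Math. \textbf{103} (1976), 1--80.

\bibitem[Wal99]{WallBook} C.~T.~C.~Wall, \emph{Surgery on Compact Manifolds}, second edition, Math. Surveys Monogr. \textbf{69}, Amer. Math. Soc., 1999.

\bibitem[Zho26]{Zhou} Z.~Zhou, \emph{Symplectic $\CP^n$ recognition and filling rigidity via Rabinowitz Floer homology}, arXiv:2611.23833.

\end{thebibliography}

\end{document}
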